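\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Var}{\operatorname{Var}}

\title{Veering triangulations of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a J{\o}rgensen--Thurston theorem for veering triangulations.
Consider all pseudo-Anosov flows without perfect fits, on all hyperbolic three-manifolds of volume at most $v$.
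We show that their veering triangulations are obtained from a finite list by a bounded number of twists.
(If the invariant foliations are not orientable, we first pass to a double cover.)
Each twist is a Dehn surgery, realised by inserting layers of fan tetrahedra.
The bounds depend only on $v$; for mapping tori they are independent of the fibre.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of veering triangulations}

Veering triangulations were introduced by Agol~\cite{Agol11}.
They encode the pseudo-Anosov flows without perfect fits, and so in particular the pseudo-Anosov maps.
One would like to classify them.
With this application in view, Kalelkar, Schleimer, and Segerman~\cite{KSS} connect the essential triangulations of a manifold by 2-3 moves and V-moves.
Schleimer and Segerman~\cite{SS26} prove uniqueness for once-punctured torus bundles.
Barthelm\'e, Tsang, and Zung~\cite{BTZ} show that a cusped manifold has only finitely many veering triangulations.
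For finiteness of flows on a closed hyperbolic manifold, see also Li~\cite{Li} and Gabai--Li~\cite{GabaiLi}.

These results treat one manifold at a time.
The manifolds themselves are organised by volume~\cite[Chapter~5]{Thurston}.

\begin{theorem}[J{\o}rgensen--Thurston]
The hyperbolic three-manifolds of volume at most $v$ are Dehn fillings of a finite list of manifolds. \qed
\end{theorem}

This does not classify flows, because the filling curves lie in an unknown position with respect to the flow.
For pseudo-Anosov maps there is the universal finiteness theorem of Farb, Leininger, and Margalit~\cite{FLM}; see also~\cite{Agol11, AgolTsang}.
It assumes a bound on the normalised dilatation, and then only finitely many veering triangulations occur.
A bound on volume is much weaker.
For example, the once-punctured torus bundles with monodromy $R^aL^b$ have bounded volume, but their veering triangulations have $a+b$ tetrahedra.

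In this example the extra tetrahedra are fans, stacked in layers inside two solid tori.
A \emph{twist} is the general move of this kind.
It inserts any number of layers into a cylinder of fans; see Definition~\ref{Def:Twist}.
Our main result is that, at bounded volume, nothing else can happen.

Suppose that $\calV$ is the veering triangulation of a flow.
We set $\calV^+ = \calV$ if the invariant foliations are orientable on the complement of the singular orbits.
Otherwise $\calV^+$ is the double cover on which they become orientable.
Throughout, $C$ denotes a universal constant, which may change from line to line.

\begin{theorem}
\label{Thm:Main}
Suppose that $N$ is a closed, oriented, hyperbolic three-manifold of volume at most $v$.
Suppose that $\calV$ is the veering triangulation of a pseudo-Anosov flow on $N$ without perfect fits.
Then $\calV^+$ is obtained, by at most $e^{Cv}$ twists, from a veering triangulation with at most $\exp(e^{Cv})$ tetrahedra.
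\end{theorem}

\begin{corollary}
\label{Cor:Cusped}
The same conclusion holds for every transverse veering triangulation $\calV$ of a cusped hyperbolic three-manifold of volume at most $v$.
\end{corollary}

In particular this applies to all pseudo-Anosov maps, of all surfaces, whose mapping tori have volume at most $v$.
Brock's theorem~\cite{Brock} also describes the monodromies of bounded volume, but its constants depend on the surface.

The amount of twisting is controlled by short geodesics.
So, at bounded volume, the size of $\calV$ is polynomial in the reciprocal of the systole.

\begin{corollary}
\label{Cor:Size}
Suppose, in Theorem~\ref{Thm:Main}, that all closed geodesics in $N$ have length at least $\epsilon$, where $\epsilon \leq 1$.
Then $\calV$ has at most $(2/\epsilon)^{\exp(Cv)}$ tetrahedra.
\end{corollary}

We do not treat flows with perfect fits.
Also, when $\calV^+ \neq \calV$, we do not show that the twists can be made in $\calV$ itself.

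\subsection{Outline}

In Section~\ref{Sec:Background} we arrange the fans of one colour into \emph{grids} and define twists.
These are close relatives of the shearing regions of Schleimer and Segerman~\cite{SSDynamic}, the walls of Agol and Tsang~\cite{AgolTsang}, and the horizontal and vertical surgeries of Tsang~\cite{TsangSurgery}.

In Section~\ref{Sec:Walls} we put an equidistributed Kahn--Markovi\'c surface into normal position.
We measure it using the combinatorial area of Casson and Lackenby~\cite{Lackenby} and an angle structure of Futer and Gu\'eritaud~\cite{FG13}.
This gives a pseudo-metric on the faces of the triangulation that bounds hyperbolic length from above.
In Section~\ref{Sec:Counting} we use it to count the toggles, and then the grids that do not overlap themselves too often.
The toggle count is an inequality asked for by Worden~\cite{Worden}, who notes that it would follow from a conjecture of Casson.

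Section~\ref{Sec:Untwisting} is combinatorial.
We show that a grid with many overlaps lies in a cylinder, and that untwisting this cylinder lowers our count of grids.
We finish the proofs in Section~\ref{Sec:Proofs}.

\section{Background}
\label{Sec:Background}

\subsection{Veering triangulations}

All of our veering triangulations are transverse.
Each tetrahedron has a top edge and a bottom edge, called its \emph{diagonals}.
The four \emph{equatorial} edges are alternately red and blue.
A tetrahedron is a \emph{toggle} if its diagonals have different colours.
Otherwise it is a \emph{fan}, and it takes the colour of its diagonals.

Each face has two edges of one colour, and it takes that colour.
The third edge is its \emph{base}; the vertex opposite the base is its \emph{apex}.
We use the following standard facts~\cite{Agol11, FG13}.

\begin{enumerate}
\item[(V1)] Consider the two edges of a face other than its base.
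One is the top edge of the tetrahedron below, and the other is the bottom edge of the tetrahedron above.
\item[(V2)] Each edge $e$ is the top edge of one tetrahedron and the bottom edge of one.
The other tetrahedra about $e$ form two \emph{sides}.
A side is either a single fan of the colour of $e$, or it is a toggle, followed by zero or more fans of the other colour, followed by a toggle.
\end{enumerate}

We call a side of the second kind a \emph{strip} with base $e$.
The faces interior to the strip have base $e$, and the strip takes their colour.
Every face is interior to exactly one strip.

A red edge $e$ thus lies in four red faces.
Their apexes alternate between the two ends of $e$.
These faces divide the tetrahedra about $e$ into four \emph{corners}.
A corner is \emph{filled} if it consists of one red fan.
An unfilled corner is a toggle or a blue strip.
Here and below, statements about red also hold for blue.

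\subsection{Flows}

Suppose that $N$ and $\calV$ are as in Theorem~\ref{Thm:Main}.
So $\calV$ triangulates the complement of the singular orbits.
Set $G = \pi_1(N)$.
For $g \in G$, let $\ell(g)$ be its translation length in $\HH^3$.
Let $\widehat{\calV}$ be the preimage of $\calV$ in the universal cover of $N$.
The group $G$ acts freely on its edges, faces, and tetrahedra.

In the construction of Agol and Gu\'eritaud, these cells correspond to rectangles in the orbit space; see~\cite[Section~4]{LMT}.
The \emph{shadow} of a cell is the set of vertical leaves meeting the interior of its rectangle.
The following facts are immediate from the construction.

\begin{enumerate}
\item[(F1)] A cell of $\widehat{\calV}$ is determined by its set of ideal vertices.
\item[(F2)] Shadows of tetrahedra do not grow as we pass upwards through a face.
An edge and the tetrahedron above it have the same shadow.
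If a tetrahedron has a red top edge then its two blue equatorial edges have disjoint shadows.
\item[(F3)] About a lift of a singular orbit with $p \geq 3$ prongs, the ends of edges lie in $2p$ quadrants.
The quadrants are alternately red and blue.
Each cusp triangle has its vertices in two adjacent quadrants.
\end{enumerate}

The triangulation $\calV^+$ is \emph{edge-oriented}.
That is, each edge has a left end and a right end, and the apex of any face is the same end of both edges that meet there.

\subsection{Charts and grids}

Suppose that we are given an edge-oriented veering triangulation.
In a red fan, one blue edge joins the left ends of the red edges.
We call the top and bottom faces containing it \emph{north} and \emph{south}.
We call the other top and bottom faces \emph{east} and \emph{west}.
When red fans share a face, north is glued to south or east is glued to west.

A \emph{square} is a unit square of the lattice $\ZZ^2$.

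\begin{definition}
A \emph{chart} is a map from a set of squares to the red fans, such that adjacent squares go to fans glued along the corresponding faces.
A \emph{grid} is a chart on a rectangle, considered up to translation.
Its \emph{multiplicity} is the largest number of its squares going to one fan.
A grid is \emph{plain} if its multiplicity is at most $2500$.
\end{definition}

A chart sends lattice points to red edges, unit segments to red faces, and rows and columns into strips.
We often use the following \emph{continuation principle}.
If two charts agree on a square then they agree along any path of adjacent squares that starts there and stays in both domains.

A face on the boundary of a grid is an \emph{end face} if the tetrahedron beyond it is a toggle.
Suppose that a side of a grid has no end face.
Since each red edge has exactly four corners, the grid extends across that side.
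A grid is \emph{maximal} if each of its four sides has an end face.
Strips are finite.
Thus every grid extends to a maximal grid, and there are finitely many maximal grids.

\subsection{Twists}

Suppose that $u_1$ and $u_2$ are positive integers.
Set $u = (u_1, -u_2)$.
The \emph{level} of a point $(x,y)$ is
\[
\lambda(x,y) = x/u_1 + y/u_2.
\]
The level of a square, or of a unit segment, is that of its centre.
Levels are invariant under translation by $u$.
Adjacent squares have levels differing by at most one.
We allow the direction of the $y$--axis to be reversed; this covers translations of positive slope.

\begin{definition}
\label{Def:Twist}
Suppose that $J$ is an interval.
A \emph{cylinder} is a chart $\iota$, defined on all squares with level in $J$, such that $\iota(z) = \iota(z')$ if and only if $z' - z \in \ZZ u$.

Suppose that $t$ is a positive integer and that $[l-2,\, l+t+2] \subset J$.
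Remove the fans with levels in $[l,\, l+t)$.
Close up each resulting gap in a strip by gluing its two exposed faces, base to base.
We call this move an \emph{untwist}.
Its inverse is a \emph{twist}.
\end{definition}

\begin{lemma}
\label{Lem:Untwist}
An untwist produces an edge-oriented veering triangulation, with the same toggles and the same blue grids.
\end{lemma}

\begin{proof}
Each row of the cylinder loses $tu_1$ consecutive fans, and each column loses $tu_2$.
The vectors $(tu_1,0)$ and $(0,tu_2)$ differ by $tu$.
So the formula
\begin{equation}
\label{Eqn:NewChart}
\iota'(z) =
\begin{cases}
\iota(z) & \text{if } \lambda(z) < l, \\
\iota(z + (tu_1,0)) & \text{if } \lambda(z) \geq l
\end{cases}
\end{equation}
defines a chart in the new triangulation.
Thus every red edge affected by the move is again surrounded by four red fans, and it is a diagonal of exactly two.
A blue edge only loses fans from its strips.
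The new gluings respect colours, co-orientations, and left and right ends.
\end{proof}

\begin{remark}
A twist is a Dehn surgery.
Delete neighbourhoods of the cusps and of the blue edges.
Each red fan becomes a square times an interval, so a cylinder becomes an annulus times an interval.
Meridians of blue edges run along the columns on one annulus and along the rows on the other.
The move changes one system of arcs, relative to the other, by $t$ Dehn twists.
So it only refills this solid torus.
We do not use this remark in the proofs.
\end{remark}

\section{Measuring with a surface}
\label{Sec:Walls}

In this section and the next, $N$ and $\calV$ are as in Theorem~\ref{Thm:Main}.
The volume of $N$ has a universal positive lower bound, so we may absorb additive constants into $Cv$.
Our goal is the following.

\begin{proposition}
\label{Prop:Metric}
There are a pseudo-metric $d$ on the faces of $\widehat{\calV}$, a function $\omega \geq 0$ on the tetrahedra, and a function $q \geq 0$ on the fans.
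These are $G$--invariant and have the following properties.
\begin{enumerate}
\item \label{Itm:Length} For every face $f$ and every $g \in G$ we have $d(f, gf) \geq \ell(g)$.
\item \label{Itm:Total} The sum of $\omega$ over the tetrahedra of $\calV$ is at most $Cv$.
\item \label{Itm:Cost} Suppose that $f$ and $f'$ are faces of a tetrahedron $T$.
If $T$ is a toggle, or if $f$ and $f'$ have the same base, then $d(f,f') \leq \omega(T)$.
Otherwise $d(f,f') \leq \omega(T) + q(T)$.
\item \label{Itm:Wave} Suppose that $e$ is an edge.
Let $q_1, \ldots, q_4$ be the values of $q$ on its corners, in cyclic order, taking zero on unfilled corners.
Let $\omega(e)$ be the sum of $\omega$ over the tetrahedra about $e$.
Then
\[
|q_1 - q_2 + q_3 - q_4| \leq \omega(e).
\]
\end{enumerate}
\end{proposition}

\subsection{An equidistributed surface}

We use the following refinement of the theorem of Kahn and Markovi\'c~\cite{KM}.
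It is due to Labourie and to Lowe and Neves; see Al Assal~\cite[Theorem~1.1]{AlAssal}.
The statement about curvature uses~\cite{Seppi}.

\begin{theorem}
\label{Thm:Equi}
There are $\pi_1$--injective, quasi-Fuchsian, minimal immersions $F_n \to N$ of closed, connected, orientable surfaces with the following properties.
Their principal curvatures tend uniformly to zero.
Their normalised area measures, on the bundle of tangent planes of $N$, converge weakly to the normalised Haar measure. \qed
\end{theorem}

For such a surface $F$, its \emph{walls} are its lifts to $\HH^3$, indexed by $G/\pi_1(F)$.

\begin{lemma}
\label{Lem:Crofton}
There is a universal constant $c > 0$ so that, for large $n$, the surface $F = F_n$ has the following property.
Suppose that $g \in G$ is non-trivial.
Then at least $c\,|\chi(F)|\,\ell(g)/\vol(N)$ orbits of walls, under $\langle g \rangle$, separate the fixed points of $g$.
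\end{lemma}

\begin{proof}
For each unit tangent vector $\xi$ of $\HH^3$, take a continuous bump function on the tangent planes of $\HH^3$, supported in a small neighbourhood of $\xi^\perp$.
We make this choice equivariantly under all isometries.
As $N$ is compact, the weak convergence is uniform in $\xi$.
Also $\area(F_n)/|\chi(F_n)|$ tends to $2\pi$.
So, for large $n$, the integral of each bump function over all walls is at least a universal positive multiple of $|\chi(F)|/\vol(N)$.

For large $n$ a wall is close to its tangent geodesic plane, both on compact sets and at infinity.
Suppose that a wall meets the support of the bump function for $\xi$.
Then it contributes at most a universal constant to the integral.
It separates the ends of the geodesic through $\xi$.
It misses the supports for those vectors along this geodesic that are at distance one or more from $\xi$.

Now place vectors along the axis of $g$, at unit spacing.
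Each has at least $c\,|\chi(F)|/\vol(N)$ separating walls of its own.
Over $k$ periods of $g$, one orbit supplies at most $k$ of these walls, plus a number independent of $k$.
Let $k$ tend to infinity.
\end{proof}

We fix this surface $F$.
Its fundamental group is separable~\cite{Agol13}, so $F$ lifts, up to homotopy, to an embedding in a finite cover of $N$.
In that cover we isotope $F$ to meet the singular orbits minimally, say in $m$ points.
The punctured surface $F^\circ$ is incompressible and boundary incompressible.
We isotope it into normal position with respect to the lift of $\calV$; see~\cite[Section~2]{FG09}.
From now on the walls are the lifts of this normalised surface, together with their translates by $G$.
Each is a properly embedded plane, boundedly homotopic to the original wall.

\subsection{Normal discs}

A truncated tetrahedron has four hexagons and four cusp triangles.
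It has six \emph{long} edges and twelve \emph{short} edges.
A normal arc in a hexagon is of one of three kinds.
A \emph{corner arc} joins two long edges, and so cuts off a short edge.
An \emph{edge arc} joins two short edges, and so is parallel to a long edge.
A \emph{spoke} joins a short edge to the opposite long edge.
A normal arc in a cusp triangle joins distinct sides.

Suppose that we have dihedral angles summing to $2\pi$ about each edge.
Suppose that a normal disc $D$ has $k$ arcs in cusp triangles, and that it crosses long edges with angles $\alpha_1, \ldots, \alpha_n$.
Its \emph{area} is
\[
\area(D) = (k-2)\pi + \sum_i (\pi - \alpha_i).
\]
By the combinatorial Gauss--Bonnet theorem, the total area is
\begin{equation}
\label{Eqn:GB}
-2\pi\chi(F^\circ) = 2\pi|\chi(F)| + 2\pi m.
\end{equation}
In particular it does not depend on the angles.

\begin{lemma}
\label{Lem:Area}
The total area is at most $6\pi|\chi(F)|$.
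\end{lemma}

\begin{proof}
We use the taut angles: $\pi$ on diagonals and zero on equatorial edges.
Give red edges the value one and blue edges the value zero.
Each point of $\partial F^\circ$ on a short edge is the end of an arc in a hexagon.
If this is an edge arc then the point takes the value of the parallel long edge.
If it is a spoke then the point takes the average of the values at the two ends of its short edge.
Let $\Var(D)$ be the sum, over the arcs of $D$ in cusp triangles, of the absolute difference of the values at their ends.
By (F3) each meridian has variation at least six.
So $\sum_D \Var(D) \geq 6m$.

Suppose that $D$ crosses equatorial edges $j$ times.
So $\area(D) = (j+k-2)\pi$.
Let $s$ be the number of its spokes ending on diagonals.
Let $s'$ be the number of its spokes ending on an equatorial edge that is not the base of their face.
By (V1) we have $\sum_D s = \sum_D s'$.
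We claim that
\begin{equation}
\label{Eqn:Transfer}
\area(D) + \frac{\pi}{4}(s - s') \geq \frac{\pi}{2}\Var(D).
\end{equation}

If $k = 0$ then $j \geq 2$, because no face contains both diagonals.
So the claim holds.
Suppose that $k > 0$ and that there are no spokes.
Then all arcs in hexagons are edge arcs.
So $k \geq 2$, and $\Var(D)$ is even, is at most $k$, and vanishes when $k = 2$.
Again the claim holds.

Suppose that there are spokes.
Those counted by $s$ or $s'$ give the value $1/2$.
Thus $\Var(D) \leq k - (s+s')/2$.
So it suffices to show that $2j + s + k \geq 4$.
There are at least two spokes, and at most two end at each crossing.
Hence $2j + s \geq 2$, which deals with $k \geq 2$.
If $k = 1$ then the two spokes end on distinct edges of one face.
These are not both diagonals, so $2j + s \geq 3$.

Summing \eqref{Eqn:Transfer} shows that the total area is at least $3\pi m$.
By \eqref{Eqn:GB} we get $m \leq 2|\chi(F)|$, and the lemma follows.
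\end{proof}

We now switch to the following angles, from~\cite{FG13}.
In a toggle all angles are $\pi/3$.
In a fan the diagonals have angle $\pi/3$, the equatorial edges of the fan's colour have angle $2\pi/3$, and the other two edges have angle zero.
By (V2) each side of an edge has total angle $2\pi/3$.
So the angles about each edge sum to $2\pi$.

\begin{lemma}
\label{Lem:Flat}
Every normal disc has non-negative area.
A disc of positive area satisfies $1 + n \leq C \area(D)$.
A disc of area zero is one of the following.
\begin{itemize}
\item A triangle cutting off a cusp.
\item A bigon cutting off a long edge.
\item In a fan, a disc with two spokes and one corner arc, cutting off an edge of angle zero together with the cusp at one of its ends.
\item In a fan, a \emph{flat quad}, separating the two edges of angle zero.
\end{itemize}
\end{lemma}

\begin{proof}
The angles on the three edges of a face sum to $\pi$.
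So the exterior angles on two of them sum to $\pi$ plus the angle on the third.

Suppose that $k = 0$.
Triangles have area zero.
The area of a quad is twice the angle on the edges that it misses.
If $n \geq 5$ then the area is at least $n\pi/2 - 2\pi > 0$.

Suppose that $k = 1$.
The two spokes end on distinct edges of one face.
So the area is at least the angle on the third edge of that face, with equality only when $n = 2$.
Area zero gives the third case.

If $k = 2$ then the area vanishes only when $n = 0$, giving a bigon.
If $k \geq 3$ then the area is positive.
Finally, all areas are multiples of $\pi/3$ and all exterior angles are at least $\pi/3$.
This gives the bound on $n$.
\end{proof}

\subsection{The pseudo-metric}

We give each normal arc in a hexagon a \emph{near side}.
For a corner arc this contains the short edge that it cuts off.
For an edge arc it contains the parallel long edge.
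For a spoke starting at an end of the base, it contains the base.
For spokes starting at the apex, we fix one choice for each face of $\calV$.

A near side contains at most three of the six vertices of the hexagon, with equality only for spokes.
Disjoint spokes have nested near sides.
So the near sides of two disjoint arcs never cover the hexagon.
Thus, for each wall $W$ and each face $f$, exactly one component of $f - W$ is on the far side of every arc of $f \cap W$.
We say that $W$ \emph{separates} two faces if it separates these components.

\begin{proof}[Proof of Proposition~\ref{Prop:Metric}]
We multiply all of the following counts by $\vol(N)/(c\,|\chi(F)|)$.
Let $d(f,f')$ count the walls separating $f$ from $f'$.
Let $q(T)$ count the flat quads of all walls in $T$.
Let $\omega(T)$ be the sum of $1+n$ over the discs of positive area, of all walls, in $T$.

Suppose that a wall separates the fixed points of $g$.
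Then it separates $g^{-k}f$ from $g^k f$ for large $k$.
So some translate of it, by a power of $g$, separates $f$ from $gf$.
Now \eqref{Itm:Length} follows from Lemma~\ref{Lem:Crofton}.
Property \eqref{Itm:Total} follows from Lemmas~\ref{Lem:Area} and~\ref{Lem:Flat}.

Each of the first three discs of Lemma~\ref{Lem:Flat} has a side that meets the hexagons exactly in the near sides of its arcs.
So it separates no two faces.
A flat quad cuts off the apex in every face.
So it does not separate faces with the same base.
This gives \eqref{Itm:Cost}.

For \eqref{Itm:Wave}, suppose that $e$ is red.
Fix a wall and a point where it crosses $e$.
In the $i$th red face at $e$, consider the arc ending at this point.
Set $x_i = 1$ if its near side contains the apex, and set $x_i = 0$ otherwise.
Consider the discs at this point in the corner between the $i$th and the $(i+1)$th faces.
If there is a flat quad of a red fan then $x_i + x_{i+1} - 1 = 1$.
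(The flat quads of blue fans miss $e$.)
If all of the discs are of the first three kinds, then the same end of $e$ is on the near side throughout the corner.
As the apexes alternate, we get $x_i + x_{i+1} - 1 = 0$.
Otherwise one of the discs has positive area, and $|x_i + x_{i+1} - 1| \leq 1$.
The alternating sum of $x_i + x_{i+1} - 1$ over the four corners vanishes.
Summing over all walls and points gives \eqref{Itm:Wave}.
\end{proof}

\section{Counting toggles and grids}
\label{Sec:Counting}

\subsection{Steps}

Let $h$ be the number of toggles of $\calV$.
We call a toggle \emph{rising} if its top edge is red.
Red strips run from rising toggles to the other toggles, two at each end.
So there are $h/2$ rising toggles.

A \emph{step} is the following path.
Start at a rising toggle.
Follow one of its two red strips upwards, say with base $e$.
Leave the last toggle of this strip through the top face containing $e$.
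Then follow the blue strip through that face up to its end, which is a rising toggle.

Every strip is used by exactly one step.
So the steps are the $h$ edges of a directed graph on the rising toggles of $\calV$.
Every vertex has two incoming and two outgoing edges.
Choose a reference face in each rising toggle.
The \emph{cost} of a step is the distance, in $\widehat{\calV}$, between the reference faces at its ends.
By Proposition~\ref{Prop:Metric}, the total cost $K$ of all $h$ steps is at most $Cv$.

A step along the strip with base $e$ passes through the tetrahedron above $e$.
So (F2) gives the following.

\begin{lemma}
\label{Lem:Distinct}
The $2^k$ walks of $k$ steps from a rising toggle of $\widehat{\calV}$ end at toggles with pairwise disjoint shadows. \qed
\end{lemma}

The next estimate does not involve the injectivity radius of $N$.

\begin{lemma}
\label{Lem:Ball}
Suppose that $f$ is a face of a toggle of $\widehat{\calV}$.
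Suppose that $r \geq 0$.
Then at most $e^{C(r+v)}$ elements $g \in G$ satisfy $d(f,gf) \leq r$.
\end{lemma}

\begin{proof}
Every toggle lies on a step, so $f$ is within $Cv$ of a reference face.
Thus we may assume that $f$ is the reference face of a rising toggle $T$.
In the graph of steps, each edge lies on a directed cycle that repeats no edge.
Taking one for each edge leaving $T$ gives elements $g_1$ and $g_2$ with $d(f, g_i f) \leq K$.
The shadows of $g_1T$ and $g_2T$ are disjoint, and are contained in that of $T$.
So $g_1g_2T$ and $g_2g_1T$ have disjoint shadows.
Thus $g_1$ and $g_2$ do not commute.

Let $S$ consist of $g_1$, $g_2$, and any finite set of elements as in the statement.
By Proposition~\ref{Prop:Metric}\eqref{Itm:Length}, we have $\ell(g) \leq r+K$ and $\ell(gg') \leq 2(r+K)$ for all $g, g' \in S$.
Breuillard and Fujiwara~\cite[Theorem~1.4]{BF} show that a finite set of isometries of $\HH^3$, satisfying these two bounds, moves some point $o$ by at most $r' = r + K + C$.

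The ball of radius $r'$ about $o$ does not lie in a lift of a Margulis tube.
For if it did then $g_1$ and $g_2$ would stabilise that lift, and so would commute.
Thus the ball contains a point $o'$ of the thick part.
Every element of $S$ moves $o'$ by at most $3r'$.
The orbit of $o'$ is uniformly separated.
Comparing volumes gives $|S| \leq Ce^{6r'}$.
\end{proof}

\begin{lemma}
\label{Lem:Toggles}
We have $h \leq Cv$.
\end{lemma}

\begin{proof}
Start at a uniformly random rising toggle of $\calV$ and take $k$ random steps.
Each step is uniformly distributed, so the expected cost is $kK/h$.
Thus, for some starting toggle, at least half of the $2^k$ walks cost at most $2kK/h$.
Lift these to $\widehat{\calV}$, with a common start.
By Lemma~\ref{Lem:Distinct} their ends are distinct.
At least $2^k/h$ of the ends lie in one $G$--orbit.
Their reference faces are within $4kK/h$ of one another.
So Lemma~\ref{Lem:Ball} gives
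\[
2^k/h \leq \exp\bigl(C(4kK/h + v)\bigr).
\]
Letting $k$ tend to infinity gives $h \leq CK$.
\end{proof}

\subsection{Plain grids}

A grid of $\calV^+$ projects to $\calV$ and then lifts to $\widehat{\calV}$.

\begin{lemma}
\label{Lem:Across}
Suppose that $Q$ is a plain grid of $\calV^+$, lifted to $\widehat{\calV}$.
Suppose that $f$ and $f'$ are end faces on its west and east sides.
Then $d(f,f') \leq Cv$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the sum of $\omega(e)$ over the lattice points of $Q$.
Since $Q$ is plain, each edge of $\calV$ appears a bounded number of times.
So $\Omega \leq Cv$.

Number the columns of $Q$ from $0$ to $p-1$.
Let $q(i,j)$ be the value of $q$ in column $i$ and row $j$.
For $i = -1$ and $i = p$ we use the fan just beyond $Q$; if there is an end face we use zero.
Suppose that $f$ is in row $j$ and that $f'$ is in row $j'$.
Apply Proposition~\ref{Prop:Metric}\eqref{Itm:Wave} at all lattice points of $Q$ between these two rows.
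The sum telescopes, giving
\[
|q(-1,j) - q(-1,j') - q(p,j) + q(p,j')| \leq \Omega.
\]
The first and last terms vanish, and $q$ is non-negative.
Thus $q(p,j) \leq \Omega$.

We now travel from $f$ to $f'$, using Proposition~\ref{Prop:Metric}\eqref{Itm:Cost}.
Following row $j$ to the east side costs at most $\Omega$.
Each lattice point on the east side has a red face leaving $Q$ eastwards.
Crossing a corner, to reach one of these faces, costs at most $\Omega + q(p,j)$.
Consecutive such faces either lie in a fan and have the same base, or are joined through two unfilled corners.
So, at a further cost of at most $\Omega$, we reach the one at an endpoint of $f'$.
One more unfilled corner takes us to $f'$.
Thus $d(f,f') \leq 5\Omega$.
\end{proof}

\begin{proposition}
\label{Prop:Count}
The triangulation $\calV^+$ has at most $e^{Cv}$ plain maximal grids.
\end{proposition}

\begin{proof}
Lift such a grid to $\widehat{\calV}$.
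Choose end faces $f$ and $f'$ on its west and east sides.
The pair $(f,f')$ determines the lifted grid, as follows.
By (F1), the faces of the strip starting at $f$ have distinct apexes.
The row of $f$ is the part of this strip up to the face with the same apex as $f'$.
The grid is obtained by extending this row north and south as far as possible.

So each $G$--orbit of pairs accounts for at most two grids of $\calV^+$.
There are at most $4h$ orbits of faces of toggles.
The result now follows from Lemmas~\ref{Lem:Ball}, \ref{Lem:Toggles}, and~\ref{Lem:Across}.
\end{proof}

\section{Untwisting}
\label{Sec:Untwisting}

In this section we work in an arbitrary edge-oriented veering triangulation.
Let $\Phi$ be the number of its plain maximal red grids.

\subsection{Finding a cylinder}
\label{Sec:Cylinder}

A \emph{shift} of a grid is a non-zero vector $w$ such that some squares $z$ and $z+w$ of the grid go to the same fan.
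By continuation, this then holds whenever $z$ and $z+w$ both lie in the grid.
Strips are finite, so both coordinates of a shift are non-zero.

Suppose that a $p \times r$ grid has multiplicity more than $k^2$.
Cutting it into $k^2$ equal rectangles, we find a shift with $|w_1| < p/k$ and $|w_2| < r/k$.
We call such a shift \emph{$k$--small}.

Suppose now that $R = [0,p] \times [0,r]$ is a maximal grid of multiplicity more than $k^2$, where $k \geq 50$.
Choose a $k$--small shift $u$ whose first coordinate is as small as possible in absolute value.
Reversing the $y$--axis if necessary, we write $u = (u_1, -u_2)$ with $u_1, u_2 > 0$.
We measure widths in units of $u_1$ and heights in units of $u_2$.
We call these units \emph{periods}.
The levels in $R$ run from zero to
\[
\Lambda = p/u_1 + r/u_2 > 2k.
\]

The grid $R$ extends to a $u$--invariant chart $\iota$ on the union $B$ of the rectangles $R + nu$, for $n \in \ZZ$.
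A line of level in $[1, \Lambda-1]$ crosses $R$ in a segment at least one period wide.
So $B$ contains all squares with levels in $[1, \Lambda-1]$.

No translate of an end face, by $\pm u$, is interior to $R$.
So the end faces on the west and south sides are within one period of $(0,0)$.
Those on the east and north sides are within one period of $(p,r)$.
It follows that
\[
R_n = [0,\, p + nu_1] \times [0,\, r - nu_2]
\]
is a maximal grid contained in $B$, provided that its width and height exceed one period.

\begin{lemma}
\label{Lem:Embedded}
Suppose that $z$ and $z'$ are squares of $B$ with $\iota(z) = \iota(z')$.
Suppose that $z'$ has level in $[7, \Lambda-7]$.
Then $z' - z \in \ZZ u$.
\end{lemma}

\begin{proof}
Moving both squares along their rows, we may assume that both have levels in $[3, \Lambda-3]$.
Set $w = z' - z$ and $\delta = \lambda(w)$.
Swapping the squares if necessary, we have $0 \leq \delta \leq \Lambda - 6$.
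The squares with levels in $[1, \Lambda-1-\delta]$ form a connected set.
By continuation, $\iota(y+w) = \iota(y)$ for all such squares $y$.

Suppose that $\delta > 0$.
Replacing $w$ by a multiple, we may assume that $2 \leq \delta \leq \Lambda-6$.
Let $y_0$ be a square of $R$ with an end face on its west side.
Continuing along its row, we get $\iota(y_0 + w) = \iota(y_0)$.
But $y_0 + w$ and its west neighbour both have levels in $[1, \Lambda-1]$.
So there is a fan beyond the end face, a contradiction.

Thus $w$ is parallel to $u$.
Reducing modulo $u$, we may assume that $0 \leq w_1 < u_1$.
If $w$ were now non-zero then it would be a $k$--small shift of $R$, contrary to the choice of $u$.
\end{proof}

So $\iota$ is a cylinder on the levels $[7, \Lambda-7]$.

\begin{lemma}
\label{Lem:Plain}
Suppose that $\iota$ is any cylinder on the levels $[7, \Lambda-7]$, where $\Lambda \geq 60$.
Suppose that $Q$ is a grid that agrees with $\iota$ on these levels.
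Suppose that the lowest and highest levels in $Q$ are within two of $0$ and of $\Lambda$, respectively.
Suppose that the width or the height of $Q$ is less than $50$ periods.
Then $Q$ is plain.
\end{lemma}

\begin{proof}
If not, then $Q$ has a $50$--small shift $w$.
Let $z$ be a central square of $Q$.
Then $z$ and $z+w$ lie in $Q$, and both have levels in $[7, \Lambda-7]$.
So $w \in \ZZ u$.
But one coordinate of $w$ is less than a period, a contradiction.
\end{proof}

\subsection{Lowering the count}

\begin{proposition}
\label{Prop:Lower}
Suppose that some maximal red grid is not plain.
Let $\mu$ be the largest multiplicity of a red grid.
Then there is an untwist that strictly decreases $\Phi$ and does not increase $\mu$.
It divides the number of tetrahedra by at most $3\mu$.
\end{proposition}

\begin{proof}
Apply Section~\ref{Sec:Cylinder} with $k = 50$.
Choose the integer $t$ so that $\Lambda' = \Lambda - t$ lies in $[60, 61)$.
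Let $D$ be the set of fans of the cylinder with levels in $[30,\, 30+t)$.
We untwist by removing $D$.
We call the newly glued faces the \emph{seam}.

By Lemma~\ref{Lem:Embedded}, no square of $B$ with any other level goes to $D$.
So \eqref{Eqn:NewChart}, with $l = 30$, gives a chart $\iota'$ on all that remains of $B$.
Its domain includes the levels $[1, \Lambda'-1]$, and it is a cylinder on the levels $[7, \Lambda'-7]$.
The end faces of the translates of $R$ survive, now at levels in $(0,1]$ and $[\Lambda'-1, \Lambda')$.

Suppose that $Q'$ is a maximal grid after the untwist.
We build a maximal grid $Q$ before the untwist.
If no interior face of $Q'$ lies on the seam, we take $Q = Q'$.

Otherwise, choose such a face, and translate $Q'$ to agree with $\iota'$ there.
We call this position of $Q'$ a \emph{pass}.
The squares of $Q'$ with levels in $[1, \Lambda'-1]$ form a connected set.
So $Q'$ agrees with $\iota'$ on all of them.
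In particular,
\begin{equation}
\label{Eqn:NoEnd}
\text{no end face of $Q'$ has level in $[2, \Lambda'-2]$.}
\end{equation}
Let $P$ and $H$ be the width and height of $Q'$, in periods.
These do not depend on the pass.
We assume that $H \leq P$; when $H > P$ we exchange the roles of rows and columns.
There are two cases.

\medskip
\noindent\emph{Case 1: $H < 5$.}
The west side of $Q'$ starts below level $30$ and spans fewer than five levels.
It contains an end face.
By \eqref{Eqn:NoEnd} it lies entirely below level seven.
Similarly the east side lies above level $\Lambda'-7$.
So, in each pass, every row of $Q'$ crosses the seam.

We restore the removed fans in every pass.
This adds $tu_1$ squares to each row for each pass, and gives a grid $Q$.
The end faces survive, so $Q$ is maximal.
A fan outside of $D$ appears equally often in $Q$ and in $Q'$.
A fan in $D$ appears in $Q$ at most as often as the nearest fan to its west outside of $D$.
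So $Q$ and $Q'$ have the same multiplicity.

\medskip
\noindent\emph{Case 2: $H \geq 5$.}
We claim that all levels in $Q'$ are at least $-2$.
Suppose not.
Then every line of level in $(0,1]$ crosses the interior of $Q'$ in a segment more than one period wide.
So $Q'$ contains, in its interior, a translate of a west end face of $R$.
From the square just east of this face, walk north or east inside $Q'$ until we reach level one.
This path stays in a translate of $R$.
By continuation $Q'$ agrees with $\iota'$ along it.
So $Q'$ has a fan beyond an end face, a contradiction.

Similarly all levels in $Q'$ are at most $\Lambda'+2$.
Thus $P + H < 65$, and so $H < 33$.
Since $P$ and $H$ are at least five, the west and south sides stay below level $\Lambda'-2$.
By \eqref{Eqn:NoEnd} their end faces have levels less than two.
Likewise the end faces on the east and north sides have levels greater than $\Lambda'-2$.
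So the levels given to a square by two passes differ by at most four.
As $\iota'$ is a cylinder, there is only one pass, up to translation by $\ZZ u$.

Let $Q$ be the rectangle with the same south-west corner and height as $Q'$, but with $tu_1$ more columns.
On squares with levels in $[1, \Lambda-1]$ we use the chart $\iota$.
On those of lower level we use $Q'$.
On those of higher level we use $Q'$, translated by $(tu_1, 0)$.
These definitions are compatible and give a grid.
The end faces survive, so $Q$ is maximal.
By Lemma~\ref{Lem:Plain}, both $Q$ and $Q'$ are plain.

\medskip
In all cases, either $Q$ and $Q'$ have the same multiplicity or both are plain.
Thus $\mu$ does not increase.

The map $Q' \mapsto Q$ is injective.
If $Q$ misses $D$ then $Q' = Q$.
If not, then the shape of $Q$ tells us whether columns or rows were added, and which case we were in.
In the first case we recover $Q'$ by removing $D$.
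In the second we recover it from the south-west square and the dimensions of $Q$.

Now choose $n$ so that $R_n$ has height in $[40, 41)$ periods.
This grid is maximal, and it is plain by Lemma~\ref{Lem:Plain}.
It meets $D$, and its width and height both exceed $33$ periods.
So it is not in the image of our map.
Thus $\Phi$ strictly decreases.

Finally, some $R_n$ has width and height at least $(\Lambda-1)/2$ periods.
Its multiplicity is at least $\Lambda/3$.
So $t+1 \leq \Lambda \leq 3\mu$.
We removed $tu_1u_2$ fans, and at least $u_1u_2$ remain.
This gives the last statement.
\end{proof}

\subsection{When all grids are plain}

\begin{lemma}
\label{Lem:Small}
Suppose that every maximal red grid is plain.
Suppose that there are $h$ toggles.
Then there are at most $h \cdot 2^{C\Phi h^2}$ red fans.
\end{lemma}

\begin{proof}
Call a lattice point of a grid \emph{marked} if it goes to an edge of a toggle.
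A plain grid has at most $Ch$ marked points.
Let $X$ be the set of non-negative integers that occur as the difference between the first coordinates of two marked points of a grid.
Every grid extends to a maximal one, so $|X| \leq C\Phi h^2$.

Suppose that $x \in X$ and that $x \geq 2$.
Take a grid realising $x$, and keep only the columns between the two marked points.
Extend it northwards until its north side has an end face.
Both endpoints of that face are marked.
At least one of them has its first coordinate strictly between those of the original two points.
So $X$ contains some $x'$ with $x/2 \leq x' < x$.
It follows that $\max X \leq 2^{|X|}$.

Every red fan lies in a strip running from west to east.
If this strip has $x$ fans then it is a grid with marked points at both ends, so $x \in X$.
There are $h$ red strips in all.
\end{proof}

\section{Proofs of the main results}
\label{Sec:Proofs}

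\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Lemma~\ref{Lem:Toggles}, the triangulation $\calV^+$ has at most $Cv$ toggles.
By Proposition~\ref{Prop:Count}, it has $\Phi \leq e^{Cv}$.
We apply Proposition~\ref{Prop:Lower} for as long as possible.
After at most $e^{Cv}$ untwists, all maximal red grids are plain and there are at most $e^{Cv}$ of them.
By Lemma~\ref{Lem:Untwist} the toggles have not changed.
So, by Lemma~\ref{Lem:Small}, at most $\exp(e^{Cv})$ red fans remain.

The blue grids have not changed either.
We repeat the argument for them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Cusped}]
Fill the cusps along long slopes, each crossing the ladderpoles of $\calV$ at least six times.
The result is a closed hyperbolic manifold $N$ of smaller volume~\cite{Thurston}.
It carries a pseudo-Anosov flow without perfect fits, whose singular orbits are the cores of the fillings~\cite[Theorem~5.1]{AgolTsang}.
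The veering triangulation of this flow is $\calV$~\cite[Chapter~2]{TsangThesis}.
Now apply Theorem~\ref{Thm:Main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Size}]
Suppose that $\calV^+$ has a maximal grid $R$ of multiplicity more than $k^2$, where $k \geq 50$.
Apply Section~\ref{Sec:Cylinder} and lift the chart $\iota$ to $\widehat{\calV}$.
Translation by $u$ is realised by some $g \in G$.
This moves the apex of one face of a strip to the apex of another.
So $g$ is non-trivial, by (F1).

Choose $n$ so that $R_n$ has height in $[40,41)$ periods.
Choose $n'$ so that $R_{n'}$ has width in $[40,41)$ periods.
Thus $n - n' > \Lambda - 82$.
Both grids are plain, by Lemma~\ref{Lem:Plain}.
They share a west end face.
If $f$ is an east end face of $R$, then $g^n f$ and $g^{n'} f$ are east end faces of these two grids.
By Proposition~\ref{Prop:Metric}\eqref{Itm:Length} and Lemma~\ref{Lem:Across},
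\[
(2k - 82)\,\epsilon \leq \ell(g^{n-n'}) \leq d(g^n f, g^{n'} f) \leq Cv.
\]
So every grid of $\calV^+$ has multiplicity at most $C(v/\epsilon)^2$.

By Proposition~\ref{Prop:Lower}, each untwist in the proof of Theorem~\ref{Thm:Main} divides the number of tetrahedra by at most $C(v/\epsilon)^2$.
There are at most $e^{Cv}$ untwists, and at most $\exp(e^{Cv})$ tetrahedra remain.
\end{proof}

\begin{remark}
Corollary~\ref{Cor:Size} gives a proof, without contact geometry, of the finiteness theorem of~\cite{BTZ} for transverse veering triangulations.
Fix a cusped manifold $M$.
On each cusp choose a basis $\alpha, \beta$ for homology, and take the slopes $\alpha + L\beta$ and $L\alpha + \beta$, with $L$ large.
Every slope meets one of these two at least three times.
So every such triangulation of $M$ comes from a flow on one of a fixed finite set of fillings.
Thus its size is bounded.
\end{remark}

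\begin{thebibliography}{99}

\bibitem{Agol11} I.~Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. \textbf{560} (2011), 1--17.

\bibitem{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AgolTsang} I.~Agol and C.~C.~Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. \textbf{24} (2024), 3401--3453.

\bibitem{AlAssal} F.~Al Assal, \emph{Limits of asymptotically Fuchsian surfaces in a closed hyperbolic 3-manifold}, arXiv:2309.02164.

\bibitem{BTZ} T.~Barthelm\'e, C.~C.~Tsang, and J.~Zung, \emph{Finiteness of veering triangulations}, arXiv:2607.10398.

\bibitem{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021), 317--391.

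\bibitem{Brock} J.~Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11} (2003), 987--999.

\bibitem{FLM} B.~Farb, C.~Leininger, and D.~Margalit, \emph{Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds}, Adv. Math. \textbf{228} (2011), 1466--1502.

\bibitem{FG09} D.~Futer and F.~Gu\'eritaud, \emph{Angled decompositions of arborescent link complements}, Proc. Lond. Math. Soc. \textbf{98} (2009), 325--364.

\bibitem{FG13} D.~Futer and F.~Gu\'eritaud, \emph{Explicit angle structures for veering triangulations}, Algebr. Geom. Topol. \textbf{13} (2013), 205--235.

\bibitem{GabaiLi} D.~Gabai and L.~Q.~Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem{KM} J.~Kahn and V.~Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

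\bibitem{KSS} T.~Kalelkar, S.~Schleimer, and H.~Segerman, \emph{Connecting essential triangulations II: via 2-3 moves only}, arXiv:2407.16509.

\bibitem{Lackenby} M.~Lackenby, \emph{Word hyperbolic Dehn surgery}, Invent. Math. \textbf{140} (2000), 243--282.

\bibitem{LMT} M.~Landry, Y.~Minsky, and S.~Taylor, \emph{Flows, growth rates, and the veering polynomial}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 3026--3107.

\bibitem{Li} L.~Q.~Li, \emph{Finiteness of singular orbits of pseudo-Anosov flows}, arXiv:2608.11377.

\bibitem{SSDynamic} S.~Schleimer and H.~Segerman, \emph{From veering triangulations to dynamic pairs}, preprint.

\bibitem{SS26} S.~Schleimer and H.~Segerman, \emph{Veering triangulations of once-punctured torus bundles are unique}, arXiv:2610.32771.

\bibitem{Seppi} A.~Seppi, \emph{Minimal discs in hyperbolic space bounded by a quasicircle at infinity}, Comment. Math. Helv. \textbf{91} (2016), 807--839.

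\bibitem{Thurston} W.~P.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1978--1981.

\bibitem{TsangSurgery} C.~C.~Tsang, \emph{Veering branched surfaces, surgeries, and geodesic flows}, New York J. Math. \textbf{29} (2023).

\bibitem{TsangThesis} C.~C.~Tsang, \emph{Veering triangulations and pseudo-Anosov flows}, PhD thesis, University of California, Berkeley, 2023.

\bibitem{Worden} W.~Worden, \emph{Experimental statistics of veering triangulations}, arXiv:1710.01198.

\end{thebibliography}

\end{document}
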